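# Thermodynamic Bethe Ansatz and the Central Charge of $\mathrm{SL}(2,\mathbb C)$ Spin Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the closed $\mathrm{SL}(2,\mathbb C)$ spin chain that generates two-dimensional fishnet graphs. We prove that, at any length $N$ and scaling dimension $\Delta$, its leading eigenvalue is given by the unique solution of a system of thermodynamic Bethe ansatz equations. From this system we derive the Basso–Zhong equation for $\Delta\sim N$. For bounded $\Delta$ we show that the effective central charge is $3+\big(3\Delta(\Delta-2)+\frac92+o(1)\big)/\log N$, the one-loop value for the sigma model on three-dimensional hyperbolic space.

*Key words:* spin chains; Baxter equation; fishnet graphs; thermodynamic Bethe ansatz; finite-size scaling

## 1 Introduction

Spin chains with $\mathrm{SL}(2,\mathbb C)$ symmetry first appeared in high-energy QCD [1, 2]. They have no highest weight vector and are treated by Sklyanin's separation of variables [3]. The Baxter operators and the separating transform were constructed in [4], and Manashov [5] proved that the transform is unitary. These results reduce the spectral problem to the Baxter equation. They do not say which solution is the ground state, or what happens to it when the chain is long. The quantization conditions have been solved numerically for short chains [6], and the thermodynamic limit has been approached by analytic continuation of Bethe energies [7].

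For the chains that generate fishnet Feynman graphs [8, 9, 10] there is a precise conjecture. Zamolodchikov [8] obtained the free energy per site from inversion relations; see also [11]. Basso and Zhong [12] went further. Starting from the thermodynamic Bethe ansatz (TBA) of $\mathcal N=4$ Yang–Mills theory, they found a linear integral equation for states whose dimension is proportional to the length. They also argued that the continuum limit is the $\mathrm{AdS}_5$ sigma model. The proposal was extended to $D$ dimensions, with target $\mathrm{AdS}_{D+1}$, in [13]. For $D=2$, which is the $\mathrm{SL}(2,\mathbb C)$ chain, the Baxter functions can now be computed numerically [14]. To our knowledge, neither the TBA equations nor the finite-size scaling they predict had been proved in any dimension.

We prove both for $D=2$ and arbitrary anisotropy. Let $\Lambda_N(\Delta)$ be the leading eigenvalue of the graph-building operator for $N$ sites of spin $s\in(0,\frac12)$, in the sector of dimension $\Delta$. Theorem 5.2 expresses it through the TBA equations, and Theorem 5.4 gives the Basso–Zhong equation. Theorem 6.5 states that, for bounded $\Delta\ge1$ and $N\to\infty$,
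$$
\log\Lambda_N(\Delta)=N\log\kappa+\frac{\pi\cot\pi s}{6N}\left(3+\frac{3\Delta(\Delta-2)+\frac92+o(1)}{\log N}\right).\tag{1.1}
$$
Here $\kappa$ is Zamolodchikov's constant, and our subject is the second term. The factor $\cot\pi s$ is the anisotropy of the lattice and equals $1$ in the isotropic case.

The bracket agrees with the sigma model. At one loop its effective central charge is $\dim+6\alpha'(\nabla^2-\frac14\mathcal R)$, where $\mathcal R$ is the scalar curvature of the target. On three-dimensional hyperbolic space of unit radius, $\nabla^2=\Delta(\Delta-2)$, $\mathcal R=-6$, and the coupling runs as $\alpha'\simeq1/(2\log N)$. Nothing about the sigma model is used in the proofs.

Several tools are borrowed. The passage from bilinear relations to integral equations and the dilogarithm computation follow [15, 16]. The same bilinear system, with another driving term, describes the $\mathrm O(4)$ sigma model [17], and logarithmic corrections in sigma model TBA systems were studied in [18]. Identifying a ground state by continuity goes back to [19]. Our barrier argument is modelled on the theory of monotone difference schemes [20]. From the separation of variables we need only the Baxter operator of [4].

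Section 2 defines the model, and Section 3 constructs the ground state. Section 4 proves a bilinear relation for its Baxter eigenvalue and shows that this eigenvalue has no zeros in the physical strip. The TBA equations are obtained in Section 5 and formula (1.1) in Section 6. Section 7 is a summary. Two appendices contain the convergence estimates and the dilogarithm identity.

## 2 $\mathrm{SL}(2,\mathbb C)$ spin chains and fishnet graphs

Throughout, $N\ge3$, $0<s<\frac12$ and $\beta=1-2s$. Site indices are taken modulo $N$. Every site carries the spins $s=\bar s$, so it is in the complementary series. The endpoint $s=\frac12$ belongs to the principal series considered in [5]. The holomorphic $L$-operators and the transfer matrix are
$$
\mathsf L_k(X)=\begin{pmatrix}X+s+z_k\partial_k&-\partial_k\\ z_k^2\partial_k+2sz_k&X-s-z_k\partial_k\end{pmatrix},\qquad t(X)=\operatorname{tr}\mathsf L_N(X)\cdots \mathsf L_1(X).
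$$
For $n\in\mathbb Z$ and $|\operatorname{Im}\nu|<1-s$, the Baxter operator of [4] can be written as
$$
[Q_n(\nu)\psi](z)=\int|Z|^{2i\nu}\Big(\frac Z{|Z|}\Big)^n\psi(w)\prod_{k=1}^N\frac{d^2w_k}{\pi|z_k-w_k|^{2s}|z_{k+1}-w_k|^{2s}|w_k-w_{k+1}|^{2\beta}},\tag{2.1}
$$
where $Z=\prod_k(z_k-w_k)/(z_{k+1}-w_k)$.

The operator $Q_0(is)$ has the kernel $\prod_k\pi^{-1}|z_k-w_k|^{-4s}|w_k-w_{k+1}|^{-2\beta}$. It adds one ring to a square lattice on a cylinder and is called the graph-building operator. The lattice is isotropic for $s=\frac14$.

A scalar state of dimension $\Delta$ is a function satisfying
$$
\psi(az_1+c,\dots,az_N+c)=|a|^{\Delta-2Ns}\psi(z),\qquad a\in\mathbb C^*,\quad c\in\mathbb C.\tag{2.2}
$$
We always assume $1\le\Delta<2Ns$. We denote by $\Lambda_N(\Delta)$ the spectral radius of $Q_0(is)$ on such functions; the space is specified in Section 3. In the fishnet theory with coupling $\xi$, the equation $\xi^{2N}\Lambda_N(\Delta)=1$ determines the dimension of $\operatorname{tr}\phi^N$.

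We use the notation
$$
\kappa=\frac{\Gamma(s)\Gamma(\frac12-s)}{2\,\Gamma(1-s)\Gamma(\frac12+s)},\qquad K(\nu)=\frac1{2\cosh\pi\nu},\qquad\chi(\nu)=\log\frac{\cosh\pi\nu+\sin\pi s}{\cosh\pi\nu-\sin\pi s},
$$
$$
E(\nu)=K(\nu+is)+K(\nu-is)=\frac{\cot\pi s}{2\pi}\,|\chi'(\nu)\coth\pi\nu|.\tag{2.3}
$$
Note that $\int K=\frac12$, $\int\nu^2K=\frac18$ and $\chi(\nu)\asymp e^{-\pi|\nu|}$.

For a sequence of functions $f_n(\nu)$ we put $\mathsf Df_n=f_{n+1}+f_{n-1}$. We regard such a sequence as a function of $\zeta=\nu+in/2$, and we write $r=(|\nu|^2+n^2/4)^{1/2}$. *Logarithmic growth* means $f=O(\log(2+r))$. Convolutions are taken in $\nu$.

## 3 Eigenfunctions

### 3.1 The ground state

Appendix A defines positive continuous weights $W_\eta$, $\eta>0$, on configurations of distinct points. They satisfy (2.2), and $W_{\eta/2}/W_\eta\to0$ when points of a configuration of unit diameter collide. Let $\mathcal C_\eta$ be the space of continuous functions satisfying (2.2) for which $\psi/W_\eta\to0$ at collisions. Its norm is $\sup|\psi|/W_\eta$. The next lemma is proved in Appendix A.

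**Lemma 3.1.** *Let $0\le c<1-s$ and let $\eta$ be small. For $|\operatorname{Im}\nu|\le c$ the integral (2.1) converges absolutely, and $|Q_n(\nu)\psi|\le C\|\psi\|W_{\eta/2}$ with $C$ independent of $n$ and $\nu$. The operator $Q_n(\nu)$ is compact on $\mathcal C_\eta$. After conjugation by $W_\eta$ it is norm continuous in $(s,\Delta)$.*

We use the following form of the Perron–Frobenius theorem [21, Chapter V]. Suppose that a compact operator on a space $C_0(\mathcal X)$ maps every nonzero nonnegative function to a strictly positive one. Then its spectral radius is an algebraically simple eigenvalue with a positive eigenfunction, and no other eigenvalue has a nonnegative eigenfunction.

**Lemma 3.2.** *There is a positive function $\psi$ such that $Q_n(\nu)\psi=q_n(\nu)\psi$ for all $n$ and $\nu$, and $\Lambda_N(\Delta)=q_0(is)$. The functions $q_n$ are holomorphic in $|\operatorname{Im}\nu|<1-s$ and bounded on closed substrips. They are even in $n$ and in $\nu$, real on the real axis, and continuous in $(s,\Delta)$. Moreover:*

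*(i) $\varepsilon^Nq_0\big(i(1-s-\varepsilon)\big)\to1$ as $\varepsilon\downarrow0$;*

*(ii) if $\Delta>1$ is fixed and $s\downarrow\Delta/2N$, then $q_n(\nu)/q_0(0)\to1$ locally uniformly.*

*Proof.* Let $\psi$ be the Perron–Frobenius eigenfunction of $Q_0(0)$. Iterating Lemma 3.1 shows that $\psi\in\mathcal C_\eta$ for every small $\eta$.

The kernels (2.1) commute [4]. The proof there replaces each triangle of the first kernel by a star and then applies the exchange relation at every intermediate vertex; both rules are listed in [5, Appendix A]. For real $\nu$ the modulus of each integrand in this computation equals the integrand at $n=\nu=0$. Hence Lemma 3.1 and Fubini's theorem justify all the steps, and $Q_n(\nu)$ commutes with $Q_0(0)$.

By simplicity, $Q_n(\nu)\psi=q_n(\nu)\psi$ for real $\nu$, and by analyticity this holds in the whole strip. Since $\psi>0$, the number $q_0(is)$ is the spectral radius of $Q_0(is)$. Boundedness and continuity follow from Lemma 3.1.

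By uniqueness, $\psi$ is invariant under cyclic shifts, under complex conjugation of the points, and under reversal of the chain. The last two operations replace $Z$ by $\bar Z$ and by $1/Z$. This gives evenness and reality. Statements (i) and (ii) are proved in Appendix A. ∎

### 3.2 The Baxter equation

Put $X=n/2+i\nu$ and $X'=n/2-i\nu$, and write $q(X,X')=q_n(\nu)$. The kernel (2.1) depends on these variables through $Z^X\bar Z^{-X'}$.

**Lemma 3.3.** *There is a polynomial*
$$
\tau(X)=2X^N+\Big[\tfrac\Delta2\big(\tfrac\Delta2-1\big)-Ns(s-1)\Big]X^{N-2}+\cdots
$$
*such that, for $|\operatorname{Im}\nu|<\frac12-s$,*
$$
\tau(X)\,q(X,X')=(X+s)^Nq(X+1,X')+(X-s)^Nq(X-1,X').\tag{3.1}
$$
*The same equation holds in $X'$.*

*Proof.* Fix distinct points $w_k$. The kernel is a product of functions $f_k(z_k)$ with holomorphic parts $(z_k-w_k)^{X-s}(z_k-w_{k-1})^{-X-s}$. In the stated strip their first derivatives are locally integrable.

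The numerical matrix $f_k^{-1}\mathsf L_k(X)f_k$ has determinant $X^2-s^2$. It maps $(1,w_{k-1})^T$ to
$$
(X-s)\,\frac{z_k-w_{k-1}}{z_k-w_k}\,(1,w_k)^T.
$$
Thus $t(X)$ multiplies the kernel by $(X+s)^NZ+(X-s)^NZ^{-1}$, in the sense of distributions.

Integrating over $w$, we find that $q(X,X')\,t(X)\psi$ equals $\psi$ times the right-hand side of (3.1). Since $q_0\ne0$ near $\nu=0$ and $t(X)$ is a polynomial, $t(X)\psi=\tau(X)\psi$ for a polynomial $\tau$.

The coefficient of $X^{N-1}$ in $t(X)$ vanishes. The coefficient of $X^{N-2}$ is the total Casimir operator minus $Ns(s-1)$, and by (2.2) the Casimir equals $\frac\Delta2(\frac\Delta2-1)$. Finally, $q(X,X')=q(X',X)$. ∎

Equation (3.1) continues each $q_n$ meromorphically to the whole plane. For large $n$ the continuation is holomorphic and bounded in $|\operatorname{Im}\nu|\le1$.

## 4 Bilinear relation, asymptotics, zeros

In this section $\theta=\Delta-1$ is positive and not an integer. Put
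$$
\lambda(X)=\frac{\Gamma(X+\frac12-s)}{\Gamma(X+\frac12+s)},\qquad b=\Lambda_N(\Delta)\Big(\frac{\Gamma(2s)}{\Gamma(1-2s)}\Big)^N .
$$

**Lemma 4.1.** *For $n\ge0$,*
$$
q_n(\nu+\tfrac i2)\,q_n(\nu-\tfrac i2)=q_{n+1}(\nu)\,q_{n-1}(\nu)+b\,\lambda(X)^N\lambda(X')^N.\tag{4.1}
$$
*As $r\to\infty$ with $|\operatorname{Im}\nu|\le\frac12$,*
$$
q_n(\nu)=r^{\Delta-2Ns}\,(C_{++}+o(1)),\qquad C_{++}\ne0.\tag{4.2}
$$
*The derivative of $\log q$ in $\nu$ and its first difference in $n$ are $O(1/r)$.*

*Proof.* At infinity, the exponents of (3.1) are $m_\pm=\frac12(1\pm\theta)-Ns$. In a sector $\Sigma=\{|\arg(X-R_0)|<3\pi/4\}$ the equation has holomorphic solutions
$$
f_\pm(X)=X^{m_\pm}\big(1+O(1/X)\big).
$$
We recall the classical construction [22]. Since $\theta\notin\mathbb Z$, there are two formal series solutions. Their truncations solve exactly an equation whose normalized coefficients differ from those of (3.1) by $O(X^{-M})$, with $M$ as large as we wish. Variation of constants along $X+1,X+2,\dots$ is then a contraction for large $R_0$. It follows also that $f_\pm$ depend continuously on $(s,\tau)$, with locally uniform error terms.

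The Casoratian of $f_\pm$ divided by $\lambda(X)^N$ is periodic and tends to $\theta$. Hence
$$
f_+(X+\tfrac12)f_-(X-\tfrac12)-f_+(X-\tfrac12)f_-(X+\tfrac12)=\theta\,\lambda(X)^N.\tag{4.3}
$$
Since $q$ solves (3.1) in both variables, for $X,X'\in\Sigma$ with $X+X'\in\mathbb Z$ we have
$$
q(X,X')=\sum_{j,k=\pm}C_{jk}\,f_j(X)f_k(X').\tag{4.4}
$$
The matrix $C$ is invariant under unit shifts of either variable, so it is a periodic function of $X$. We can compute it from the four values $q(X+a,X'+a')$, $a,a'\in\{0,1\}$, with $n$ large and $|\operatorname{Im}\nu|\le\frac12$. This shows that $C$ is entire and polynomially bounded. Therefore it is constant. It is symmetric because $q$ is.

Equations (4.3) and (4.4) give (4.1), with the constant $-\theta^2\det C$ in place of $b$, for large $|\nu|$ and hence for all $\nu$. Now take $n=0$ and $\nu=i(\frac12-s-\varepsilon)$. By Lemma 3.2(i) the left-hand side is asymptotic to $\Lambda_N\varepsilon^{-N}$. The product $q_1q_{-1}$ stays bounded, and $\lambda(X)\lambda(X')\sim\Gamma(1-2s)/(\varepsilon\Gamma(2s))$. So $-\theta^2\det C=b>0$.

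Suppose that $C_{++}=0$. Then $C_{+-}\ne0$, and for real $\nu$ and $X=re^{i\omega}$ with $|\omega|<3\pi/4$,
$$
q=r^{m_++m_-}\big(2C_{+-}\cos\theta\omega+o(1)\big).
$$
The symmetry $q_{-n}=q_n$ requires this expression to be invariant under $\omega\to\pi-\omega$. That is impossible for $\theta\notin\mathbb Z$. This proves (4.2). The last assertion follows from Cauchy's estimates, applied to the right-hand side of (4.4) as a function of two independent variables. ∎

**Lemma 4.2.** *Every $q_n$ is positive on the real axis and has no zeros in $|\operatorname{Im}\nu|\le\frac12$.*

*Proof.* Fix $N$ and $\Delta$, and let $s$ vary in $[s_0,\frac12)$, where $s_0=\Delta/2N$. Put $\hat q=q/q_0(0)$ for $s>s_0$, and $\hat q\equiv1$ for $s=s_0$. By Lemma 3.2 this family is continuous. By (3.1) and (4.4), so are $\tau$ and the matrix $\hat C$ associated with $\hat q$.

The real number $\hat C_{++}$ equals $1$ at $s_0$ and never vanishes, so it is positive. The asymptotic formula (4.2) for $\hat q$ is locally uniform in $s\in[s_0,\frac12)$.

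Let $\mathcal S$ be the set of $s$ for which no $\hat q_n$ vanishes in the closed strip. It contains $s_0$. It is open, because the uniform asymptotics confine possible zeros to a bounded set of $(n,\nu)$. For $s\in\mathcal S$, all $\hat q_n$ are positive on the real axis.

If $s>s_0$ is a limit point of $\mathcal S$, then $q_n\ge0$ on the real axis. By (4.1),
$$
|q_n(\nu\pm\tfrac i2)|^2\ge b\,|\lambda(|n|/2+i\nu)|^{2N}>0 .
$$
So there are no zeros on the boundary of the strip, and by Hurwitz's theorem there are none inside. Thus $\mathcal S$ is closed, and $\mathcal S=[s_0,\frac12)$. ∎

## 5 TBA representation

### 5.1 Finite length

Consider the system
$$
u_n=K*L_n,\qquad L_n=\log(1+Y_n),\qquad\log Y_n=\mathsf Du_n-N\chi\,\delta_{n0},\qquad n\in\mathbb Z.\tag{5.1}
$$
A continuous function of logarithmic growth is a *subsolution* if $u_n\le K*L_n$, and a *supersolution* if the opposite inequality holds.

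**Lemma 5.1.** *If $u$ is a subsolution, $v$ is a supersolution, and $u-v\to-\infty$ as $r\to\infty$, then $u\le v$.*

*Proof.* Otherwise $u-v$ has a positive maximum $m$. The function $\log(1+e^x)$ has derivative in $(0,1)$. So at the maximum point $u-v<2m\int K=m$, a contradiction. ∎

**Theorem 5.2.** *Let $1<\Delta<2Ns$. The system (5.1) has exactly one continuous solution $u=u^{N,\Delta}$ with $u=(\Delta+o(1))\log r$ as $r\to\infty$. For this solution,*
$$
\log\Lambda_N(\Delta)=N\log\kappa+\int_{\mathbb R}E(\nu)L_0(\nu)\,d\nu.\tag{5.2}
$$

*Proof.* Let $p(X)=2^{-s}\,\Gamma(\frac{X+1-s}2)/\Gamma(\frac{X+1+s}2)$ and
$$
\varphi_n(\nu)=p(|n|/2+i\nu)\,p(|n|/2-i\nu).
$$
These functions are holomorphic and have no zeros in $|\operatorname{Im}\nu|\le\frac12$, and $\varphi_n\sim r^{-2s}$. The duplication and reflection formulae give, for $n\ge0$,
$$
\varphi_n(\nu+\tfrac i2)\,\varphi_n(\nu-\tfrac i2)=\lambda(X)\lambda(X')=e^{\chi\delta_{n0}}\varphi_{n+1}\varphi_{n-1}.\tag{5.3}
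$$
Define $T_n=q_n/(\sqrt b\,\varphi_n^N)$ and $u_n=\log T_n$.

First let $\Delta\notin\mathbb Z$. Equation (4.1) becomes
$$
T_n(\nu+\tfrac i2)\,T_n(\nu-\tfrac i2)=1+Y_n(\nu).
$$
By Lemmas 4.1 and 4.2, $u_n$ is holomorphic in the closed strip and
$$
u_n=\Delta\log r+\mathrm{const}+o(1).\tag{5.4}
$$
Poisson's formula for the strip gives $u_n=K*L_n$ for $|\operatorname{Im}\nu|<\frac12$.

Next, $\Lambda_N=\sqrt b\,\varphi_0(is)^NT_0(is)$ and $\varphi_0(is)^2\,\Gamma(2s)/\Gamma(1-2s)=\kappa$. Therefore $\Lambda_N=\kappa^NT_0(is)^2$, which is (5.2).

By Lemma 5.1, $u^{N,\Delta}$ increases with $\Delta$. By Lemma 3.2, $T_n$ is continuous in $\Delta$. Hence (5.1), (5.2) and the growth condition extend to integer $\Delta$. Finally, any solution with growth rate $\Delta$ lies between $u^{N,\Delta'}$ and $u^{N,\Delta''}$ whenever $\Delta'<\Delta<\Delta''$. Uniqueness follows by continuity. ∎

### 5.2 Thermodynamic limit

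Let $P$ be the convolution with Fourier multiplier $e^{-|k|/2}$. Then $P^l$ is the Poisson integral at height $l/2$, and $(1+P^2)(K*f)=Pf$.

**Lemma 5.3.** *Let $f_n$, $n\ge m\ge0$, be continuous and of logarithmic growth. Suppose that $f_n=K*(\mathsf Df_n-\sigma_n)$ and $|\sigma_n|\le C/n^2$ for $n>m$. Then*
$$
f_n=P^{n-m}f_m-\sum_{k>m}\ \sum_{j=0}^{\min(n,k)-m-1}P^{|n-k|+1+2j}\sigma_k.\tag{5.5}
$$

*Proof.* The right-hand side has logarithmic growth and, as one checks on the Fourier multipliers, solves the same equation. So the difference $e$ of the two sides satisfies $e_m=0$ and $e_n=K*\mathsf De_n$ for $n>m$.

The function $H=\operatorname{Re}(1+n/2+i\nu)^{1/2}\ge c\sqrt r$ also solves this homogeneous equation. A positive maximum of $\pm e-\varepsilon H$ would propagate to the row $n=m$, which is impossible. Letting $\varepsilon\to0$ gives $e=0$. ∎

**Theorem 5.4.** *Let $0<\varrho<2s$, and let $\mathcal K$ be the kernel with Fourier multiplier $2/(1+e^{|k|})$. The equation*
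$$
\epsilon=\chi+\mathcal K*\min(\epsilon,0),\qquad\epsilon(\nu)=-(\varrho+o(1))\log\nu^2\quad(|\nu|\to\infty),\tag{5.6}
$$
*has exactly one continuous solution. If $N\to\infty$ and $\Delta/N\to\varrho$, then*
$$
\frac1N\log\Lambda_N(\Delta)\ \longrightarrow\ \log\kappa-\int_{\mathbb R}E\,\min(\epsilon,0)\,d\nu .
$$

This is the two-dimensional counterpart of [12, equations (3.2), (3.9), (3.10)].

*Proof.* *Upper bound.* Choose $N_1$ and $\Delta_1\in(1,2N_1s)$ with $\Delta_1/N_1>\varrho$ arbitrarily close to $\varrho$, and put $u^*=u^{N_1,\Delta_1}$. The function $\log(1+e^x)$ is subadditive, so $\lfloor N/N_1\rfloor u^*$ is a supersolution of (5.1). By Lemma 5.1, $u/N\le u^*/N_1$ for large $N$.

*Lower bound.* Take $t>0$ with $4st<\varrho$ and put
$$
v_n(\nu)=-t\log\big[\varphi_n(\nu-A)\varphi_n(\nu+A)\big]-M,\qquad\chi_A(\nu)=t\,[\chi(\nu-A)+\chi(\nu+A)].
$$
By (5.3), $v_n=K*(\mathsf Dv_n-\chi_A\delta_{n0})$. Choose $A$ so large that $\chi_A\ge\chi$ for $|\nu|\ge A$. Then choose $M$ so large that $\mathsf Dv_0\le0$ for $|\nu|\le A$. Now $Nv$ is a subsolution with growth rate $4stN$, so $u/N\ge v$ for large $N$.

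*The limit.* Since $|K'|\le\pi K$, we have $|u_n'|\le\pi u_n$. Hence every subsequence of $u/N$ has a locally uniform limit point $U$. By the two bounds it satisfies
$$
U_n=K*(\mathsf DU_n-\chi\delta_{n0})_+,\qquad U=(\varrho+o(1))\log r.\tag{5.7}
$$
Let $\tilde U$ be another solution of (5.7). For small $\varepsilon>0$, the function $(1-\varepsilon N_1)\tilde U+\varepsilon u^*$ is a strict supersolution of (5.7) with a larger growth rate. By the argument of Lemma 5.1 it dominates $U$. So $U\le\tilde U$, and by symmetry $U=\tilde U$. Thus $u/N\to U$.

Since $U\ge0$, Lemma 5.3 gives $U_n=P^{|n|}U_0$. Consequently $\epsilon=\chi-2U_1$ solves (5.6). Conversely, a solution of (5.6) yields the solution $U_n=-P^{|n|}K*\min(\epsilon,0)$ of (5.7), which proves uniqueness. Finally $L_0/N\to-\min(\epsilon,0)$, and we pass to the limit in (5.2) by dominated convergence. ∎

## 6 Finite-size corrections

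In this section $s$ is fixed, $N\to\infty$, and $\Delta=1+\theta>1$ is a non-integer in a bounded set. All constants are uniform in $N$ and $\Delta$. Put
$$
B=\frac{\log N}\pi,\qquad\rho=B^{1/4},\qquad h_n=u_n-\log(|n|+1).
$$
The driving term makes $Y_0$ very small on most of the segment $[-B,B]$. Away from this segment, (5.1) is a discretization of the Liouville equation $\nabla^2u+4e^{-2u}=0$ in the $\zeta$-plane. We show that $2e^{-u}|d\zeta|$ approaches a hyperbolic metric on the plane slit along the segment. The result is then inserted into an exact dilogarithm identity.

### 6.1 Convergence to the Liouville equation

For $n\ge1$, equation (5.1) reads
$$
h_n=K*(\mathsf Dh_n-\sigma_n),\qquad\sigma_n=-\log\Big(1-\frac{1-e^{-\mathsf Dh_n}}{(n+1)^2}\Big).\tag{6.1}
$$

**Lemma 6.1.** *We have $h\ge0$ and $u\le C\log(2+r)$. For each $\varepsilon>0$, for $|\nu|\le(1-\varepsilon)B$ and $n\ge0$,*
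$$
L_0\le C_\varepsilon e^{-cN^\varepsilon},\qquad h_0\le C_\varepsilon e^{-c\varepsilon B},\qquad h_n\le C_\varepsilon\,(n+1)\frac{\log B}B.
$$

*Proof.* The function $\log(|n|+1)$ is a subsolution. A fixed solution $u^{N_0,\Delta_0}$ with $N_0\le N$ and $\Delta_0>\Delta$ is a supersolution. Lemma 5.1 gives the first two claims.

On the given interval $N\chi\ge cN^\varepsilon$, which bounds $L_0$. The bound on $h_0=K*L_0$ follows by using this with $\varepsilon/2$. Since $0\le\sigma_n\le C/n^2$, Lemma 5.3 gives $h_n\le P^nh_0$, and the last bound follows. ∎

Let $B/2\le R\le B$ and $0\le a\le1$. Write $\zeta=R\cosh(g+i\omega)$ with $g\ge0$. The domain $\Omega=\{g>a\}$ is the exterior of an ellipse, or of the slit $[-R,R]$ if $a=0$. On $\Omega$, let $d$ be the distance to the boundary, and put
$$
V=V_{R,a}=2\,|\zeta^2-R^2|^{1/2}\,\frac{\sinh\theta(g-a)}\theta,\qquad v_\pm=\log V\pm\eta\sqrt{1+g},\qquad0<\eta\le1 .
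$$
We need four properties of these functions.

- The function $g$ is harmonic with $|\nabla g|^2=1/|\zeta^2-R^2|$. Hence $\nabla^2\log V=-4/V^2$.
- $V$ increases with $\theta$, and at $\theta=0$ the metric $2|d\zeta|/V$ is the hyperbolic metric of $\Omega$. The complement of $\Omega$ is convex, so the Schwarz lemma gives $V\ge2d$.
- Koebe's theorem gives $V\le Cd$ for $d\le R$.
- Gradient estimates for the positive harmonic function $g-a$ give $|\partial^jv_\pm|\le Cd^{-j}$ for $1\le j\le4$.

By (5.4), both $u-v_+$ and $v_--u$ tend to $-\infty$ at infinity.

**Lemma 6.2.** *Fix $a$ and $\eta$, and let $N$ be large. A positive maximum of $u-v_+$ over $\{d\ge\rho/4\}$ can be attained only where $d\le\rho$. If $R=B$, the same holds for $v_--u$.*

*Proof.* For $d\ge1$ we have
$$
\mp\big(\nabla^2v_\pm+4e^{-2v_\pm}\big)=\frac{4\,\big|1-e^{\mp2\eta\sqrt{1+g}}\big|}{V^2}+\frac{\eta\,(1+g)^{-3/2}}{4\,|\zeta^2-R^2|}\ \ge\ c\,\big(e^{-2v_\pm}+d^{-3}\big).\tag{6.2}
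$$
The term $d^{-3}$ is supplied by the first summand for $d\le R$ and by the second for $d\ge R$.

Take a point with $d>\rho$, and let $K_d$ be $K$ restricted to $[-d/2,d/2]$. At this point Taylor's formula gives
$$
K_d*\log\big(1+e^{\mathsf Dv_\pm}\big)-v_\pm=\tfrac18\big(\nabla^2v_\pm+4e^{-2v_\pm}\big)+o\big(e^{-2v_\pm}\big)+O(d^{-4}).\tag{6.3}
$$
By Lemma 6.1, replacing $K$ by $K_d$ in (5.1) costs only $O(d^{-4})$. The truncated convolution involves only points at distance at least $\rho/4$ from $\partial\Omega$.

Suppose that $u-v_+$ has a positive maximum $m$ at our point. Dropping the driving term in (5.1), we obtain
$$
u\le K_d*\log\big(1+e^{\mathsf Dv_+}\big)+m+O(d^{-4}).
$$
By (6.2) and (6.3) the right-hand side is less than $v_++m$, a contradiction.

The argument for $v_--u$ is the same with the inequalities reversed. In that case $R=B$, so the driving term is $O(e^{-\pi d/2})$ on the range of integration. ∎

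**Lemma 6.3.** *As $N\to\infty$, $u-\log V_{B,0}\to0$ uniformly for $\zeta/B$ in compact subsets of $\mathbb C\setminus[-1,1]$.*

*Proof.* Take $R=(1-\varepsilon)B$, $a=0$ and $\eta=\varepsilon$. In the layer $\rho/4\le d\le\rho$, Lemma 6.1 gives
$$
e^u\le(1+o(1))(|n|+1)\le(1+o(1))(2d+1)\le e^{v_+}.
$$
By Lemma 6.2,
$$
u\le\log V_{(1-\varepsilon)B,0}+\varepsilon\sqrt{1+g}\qquad\text{for }d\ge\rho/4.\tag{6.4}
$$

The lower bound takes two steps. First let $R=B$, $a=0$ and $\eta=1$. In the layer, $v_--u\le\log(C\rho)$. By Lemma 6.2 this inequality holds for all $d\ge\rho/4$. In particular, $e^u\ge c_\varepsilon B/\rho\gg\rho$ within distance $\rho$ of the ellipse $g=\varepsilon$.

Now let $R=B$ and $a=\eta=\varepsilon$. By the first step, $v_-\le\log(C\rho)\le u$ in the layer around the ellipse. Hence $u\ge\log V_{B,\varepsilon}-\varepsilon\sqrt{1+g}$ beyond it. It remains to let $\varepsilon\to0$. ∎

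### 6.2 Estimates near the middle of the slit

To detect a term of order $1/B$, we need $h=o(1/B)$ at bounded $\zeta$. For $n\ge0$ put
$$
\mu_n=\min\Big\{\Big(\frac{n+1}B\Big)^{5/4},\Big(\frac{n+1}B\Big)^{1/4}\Big\},\qquad M_n(\nu)=\mu_n\Big(1+\frac{|\nu|}{n+1}\Big)^{3/2}.
$$

**Lemma 6.4.** *We have $L_0\le CM_0$ and $0\le\sigma_n\le CM_n/(n+1)^2$. For $j=0,1,2$,*
$$
|\partial_\nu^jh_n|\le CM_n/(n+1)^j .
$$

*Proof.* The bound on $L_0$ follows from Lemma 6.1. It implies the bounds on $h_0=K*L_0$ and its derivatives.

*The bound on $h$.* For $|\zeta|\le R/2$ and $n\ge1$ we have $V_{R,0}=n\,(1+O(n^2/R^2))$. By (6.4) and Lemma 6.1, there is $\varepsilon_1>0$ such that $\mathsf Dh\le\frac1{10}$ for $r\le2\varepsilon_1B$ and large $N$. In this region (6.1) gives $\sigma_n\ge0.9\,\mathsf Dh_n/(n+1)^2$.

Let $t^2=\nu^2+(n+1)^2/4$ and $H=(t^2+A^2)^{5/8}$. Then $\nabla^2H\le\frac{25}{16}H/t^2$. For a large constant $A$, Taylor's formula gives $K*\mathsf DH\le(1+0.2/t^2)H$. Hence
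$$
\Big(1-\frac{0.9}{(n+1)^2}\Big)K*\mathsf DH_n\le\Big(1-\frac{0.025}{t^2}\Big)H_n,\qquad n\ge1.\tag{6.5}
$$
Consider the maximum of $h/H$ over the half-disc $n\ge0$, $r\le\varepsilon_1B$. There are three cases.

- If it is attained at $n=0$, it is $O(e^{-cB})$ by Lemma 6.1.
- If it is attained at $n\ge1$ and $r\le\varepsilon_1B/2$, it is $O(B^2e^{-cB})$ by (6.1) and (6.5). The exponential accounts for the part of the convolution outside the half-disc.
- Otherwise it is $O(B^{-5/4})$, because $h$ is bounded on the half-disc.

Thus $h\le C((1+r)/B)^{5/4}\le CM_n$ on the half-disc. Outside it, (6.4) with $\varepsilon=\frac12$ and Lemma 6.1 give
$$
h_n\le C\log\Big(2+\frac rB\Big)+\log\Big(2+\frac r{n+1}\Big)\le CM_n .
$$
The bound on $\sigma$ now follows from $\sigma_n\le\mathsf Dh_n/(n+1)^2$.

*The derivatives.* For $n=1$, put the derivatives on $K$ in (6.1). For $n\ge2$, differentiate (5.5) with $m=\lfloor n/2\rfloor$. The kernel of $\partial_\nu P^l$ is bounded by $Cl/(l+|\nu|)^3$. So if $|f|\le M_k$ and $l\le3k+2$, then $|\partial_\nu P^lf|\le CM_k/l$. This gives
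$$
|h_n'|\le\frac{CM_n}n+C\sum_{k>m}\frac{M_k}{k^2}\sum_{j<n}\frac1{|n-k|+1+2j}\le\frac{CM_n}n .
$$
In the last step, the terms with $k\le2n$ have $M_k\asymp M_n$, and the double sum of reciprocals is $O(n)$. For $k>2n$ we used $M_k\le(k/n)^{5/4}M_n$ and the bound $Cn/k$ for the inner sum.

It follows that $|\sigma_k'|\le|\mathsf Dh_k'|/(k+1)^2\le CM_k/k^3$. Now differentiate (5.5) twice, with one derivative on $h_m$ and $\sigma_k$. The same estimate gives the bound on $h_n''$. ∎

### 6.3 The central charge

**Theorem 6.5.** *For fixed $s\in(0,\frac12)$, formula (1.1) holds uniformly for $\Delta$ in bounded subsets of $[1,\infty)$.*

*Proof.* Since $\Lambda_N$ is continuous in $\Delta$, it suffices to treat sequences of non-integers $\Delta=\Delta_N>1$ converging to a limit $1+\theta$, with $\theta\ge0$. Put
$$
\Phi=N\int_0^\infty|\chi'|\,L_0\,d\nu .
$$
For $\nu\ge B/2$ we have $\coth\pi\nu=1+O(1/N)$. For $\nu\le B/2$ we have $L_0=O(e^{-c\sqrt N})$. By (2.3) and (5.2),
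$$
\log\Lambda_N-N\log\kappa=\frac{\cot\pi s}{\pi N}\,\Phi\,\big(1+O(1/N)\big)+O\big(e^{-c\sqrt N}\big).\tag{6.6}
$$

Let $F(x)=\int_{-\infty}^x\log(1+e^t)\,dt$ and $x_n=u_{n+1}-u_n$. Appendix B proves the exact identity
$$
\Phi=\frac{\pi^2}6-F(\log Y_0)+2u_1^2-x_0^2+2\sum_{n\ge1}\big[F(-\log Y_n)+x_{n-1}x_n\big]-2\sum_{n\ge0}R_n.\tag{6.7}
$$
All functions on the right are evaluated at $\nu=0$, and
$$
|R_n|\le Ce_ne_{n+1},\qquad e_n=\int e^{-\pi|\nu|}\,|L_n(\nu)-L_n(0)|\,d\nu .
$$
Appendix B also shows that the right-hand side of (6.7) equals $\pi^2/2$ when $u_n=\log(n+1)$, $Y_0=0$ and $R_n=0$. We compute the deviation from this value.

*Negligible terms.* For $n\ge1$ we have $L_n=2\log(n+1)+\mathsf Dh_n-\sigma_n$, and $h_n$ is even in $\nu$. Lemma 6.4 therefore gives $e_n\le C\mu_n/(n+1)^2$ for all $n\ge0$. Hence $\sum R_n=O(B^{-5/2})$. The term $F(\log Y_0)$ is exponentially small, and the deviation of $2u_1^2-x_0^2$ is $O(B^{-5/4})$. Consequently
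$$
\Phi=\frac{\pi^2}2+2\sum_{n\ge1}t_n+O\big(B^{-5/4}\big),
$$
where $t_n$ is the deviation of $F(-\log Y_n)+x_{n-1}x_n$.

*Differences in $n$.* By (6.1) and Lemma 6.4, at $\nu=0$,
$$
2h_n-\mathsf Dh_n=\big(2K*\mathsf Dh_n-\mathsf Dh_n\big)-2K*\sigma_n=O(\mu_n/n^2).
$$
Together with $h_n=O(\mu_n)$, this gives $h_{n+1}-h_n=O(\mu_n/(n+1))$. Hence
$$
|t_n|\le C(\mu_n+\mu_n^2)/n^2.\tag{6.8}
$$
The bound on second differences also upgrades Lemma 6.3 to convergence of first differences. Put $V(y)=V_{1,0}(iy)$. If $n/2B\to y>0$, then
$$
e^{u_n}/B\to V(y),\qquad2Bx_n\to V'(y)/V(y).
$$

*The limiting integral.* We have $F(-\log Y)\sim1/Y$ for large $Y$. By (6.8), dominated convergence applies and gives
$$
2B\sum_{n\ge1}t_n\ \longrightarrow\ I=\int_0^\infty\Big(\frac{4+V'^2}{V^2}-\frac2{y^2}\Big)dy .
$$
Substitute $y=\sinh g$. Then $V=2\cosh g\,\sinh(\theta g)/\theta$, and
$$
I=\int_0^\infty\left[\frac{\theta^2+\tanh^2g}{\cosh g}+2\frac d{dg}\Big(\frac1{\sinh g}-\frac{\theta\coth\theta g}{\cosh g}\Big)\right]dg=\frac\pi2\Big(\theta^2+\frac12\Big).
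$$
Since $B=\log N/\pi$ and $\theta^2=\Delta(\Delta-2)+1+o(1)$, we obtain
$$
\Phi=\frac{\pi^2}6\left(3+\frac{3\Delta(\Delta-2)+\frac92+o(1)}{\log N}\right).
$$
Inserting this into (6.6) proves (1.1). ∎

## 7 Summary

We have identified the ground state of the closed $\mathrm{SL}(2,\mathbb C)$ chain among the solutions of the Baxter equation: its Baxter eigenvalue has no zeros in the physical strip. This turns the spectral problem into the monotone system (5.1), which is exact at every length. For $\Delta\sim N$ the system reduces to the Basso–Zhong equation. For bounded $\Delta$ it gives the central charge $3$ and the first logarithmic correction. The slit of half-length $\log N/\pi$ in the rapidity plane accounts for the running coupling of the sigma model.

The results concern the leading scalar state in each sector, for $0<s<\frac12$. We have not proved convergence of correlation functions to those of the sigma model. The spins $(s,\bar s)=(0,1)$ of QCD are not covered, because the kernel is then not positive. In dimensions $D>2$ one would need a higher-rank replacement for (4.1).

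## A Power counting

We use the standard decomposition into scales [23]. Put $\omega(i)=(2si-Ns-\Delta/2)_+$. Let $\omega_\eta(i)=\omega(i)+\eta$ for $2\le i<N$, and $\omega_\eta(i)=\omega(i)$ for $i=0,1,N$. Note that $\omega(0)=\omega(1)=0$ and $\omega(N)=Ns-\Delta/2$.

The *clusters at scale $t$* of a finite set of points are the connected components obtained by joining points at distance at most $t$. Define
$$
\log W_\eta(z)=2\int_0^\infty\Big(\sum_{S}\omega_\eta(|S|)-\omega(N)\,\mathbf 1_{t>1}\Big)\frac{dt}t ,
$$
where $S$ runs over the clusters of $z$ at scale $t$. This weight has the properties stated in Section 3.1.

*Proof of Lemma 3.1.* Up to a constant, the modulus of the kernel is
$$
\prod_k|z_k-w_k|^{-2\gamma}\,|z_{k+1}-w_k|^{-2\alpha}\,|w_k-w_{k+1}|^{-2\beta},
$$
where $\alpha+\gamma=2s$ and $\max(\alpha,\gamma,2s)\le1-c_1$ for some $c_1>0$. We call $\gamma,\alpha,\beta$ the indices of the three types of lines.

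Let $z$ have unit diameter. Divide the $w$-space into cells according to the cluster partitions $\mathcal P_j$ of all $2N$ points at the scales $2^j$, $j\in\mathbb Z$. On a cell, every distance is comparable to the scale at which its endpoints merge. Each merger at scale $2^j$ that reduces the number of clusters containing no point $z$ contributes a factor $O(4^j)$ to the volume of the cell.

Let a cluster $S$ contain $p$ of the points $w$ and $i$ of the points $z$. Put $v=p$ if $i\ge1$, and $v=p-1$ if $i=0$. Let $e$ be the sum of the indices of the lines inside $S$. Define
$$
\deg S=v-e-\omega_\eta(p)+\omega_{\eta/2}(i),\qquad\deg\mathcal P=\sum_{S\in\mathcal P}\deg S.
$$
The degree vanishes for a single point and for the cluster of all $2N$ points. By summation by parts in $j$, a cell contributes at most
$$
C\,W_{\eta/2}(z)\prod_j4^{-\deg\mathcal P_j}\tag{A.1}
$$
to the integral of the kernel against $W_\eta(w)$. We check that all other clusters have positive degree when $\eta$ is small. For $1\le p<N$, let the points $w$ in $S$ form $a\ge1$ arcs of consecutive indices.

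(a) *$1\le p<N$ and $i\ge1$.* Let $i_1\le p-a$ be the number of points $z$ in $S$ with both neighbours $w$ in $S$. Then $e=(p-a)\beta+2si_1+e'$, where the two ends of each arc contribute $0$, $\alpha$, $\gamma$ or $2s$ to $e'$. We have both $e'\le a(1-c_1)$ and $e'\le2s(i-i_1)+a(\beta-c_1)$. Hence $v-e\ge c_1+2s(p-i)_+$, and $\deg S\ge c_1-\eta$.

(b) *$i=0$ and $p\ge2$.* If $p<N$, then $v-e\ge2s(p-1)>\omega(p)$. If $p=N$, then $\deg S=Ns+\Delta/2-1>0$.

(c) *$p=N$ and $1\le i<N$.* Here $\deg S=\omega_{\eta/2}(i)-(2si-Ns-\Delta/2)>0$.

(d) *$p=0$ and $i\ge2$.* Here $\deg S=\omega_{\eta/2}(i)>0$.

A cell is specified by a chain of partitions, the number of scales for which each one lasts, and the scale at which all the points $z$ merge. The last of these is of order one. So the sum of (A.1) over cells is bounded by finitely many products of convergent geometric series. This proves the bound in Lemma 3.1.

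The convergence is locally uniform in the parameters and in $z$ away from collisions. The image of the unit ball is therefore equicontinuous away from collisions. Near collisions it is uniformly small compared with $W_\eta$. Compactness and norm continuity follow. ∎

*Proof of Lemma 3.2(i).* Fix $z$ with distinct points and a small $\eta$, and let $\gamma=1-\varepsilon$. Clusters with $2\le i<N$ occur only on a bounded range of scales. In case (a), $v-e\ge\beta$ if $i=N$, and $v-e\ge2s(p-1)$ if $i=1$. So among the remaining clusters only the pairs $\{z_k,w_k\}$ have a degree that tends to zero, and this degree is $\varepsilon$.

The region where some $w_k$ stays away from $z_k$ therefore contributes $O(\varepsilon^{1-N})$. In the remaining region, each factor $\varepsilon\pi^{-1}|z_k-w_k|^{2\varepsilon-2}$ tends to a delta function. The other factors of the kernel cancel at $w=z$, because $\alpha\to-\beta$. ∎

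*Proof of Lemma 3.2(ii).* Let $\delta=2Ns-\Delta\to0$. Only one partition has a degree that tends to zero, namely $\{z_1,\dots,z_N\},\{w_1\},\dots,\{w_N\}$, with degree $\delta/2$. So the constant in Lemma 3.1 is $O(1/\delta)$.

Take $\psi_1\ge0$ supported on a compact set of shapes. Integrate over configurations $w$ of such shapes whose size and distance from $z$ are both of order $t\gg1$. This gives $Q_0(0)\psi_1\ge c\,\psi_1\int^\infty t^{-\delta-1}dt$, so $q_0(0)\ge c/\delta$.

It follows that the eigenfunction with $\|\psi\|=1$ obeys $\psi\le CW_{\eta/2}$. Hence it attains its norm at a configuration $z$ in a fixed compact set. At this $z$, the region $\min_k|w_k-z_1|\le A$ contributes at most $C_A$ to (2.1), since the exceptional partition lasts only $O(\log A)$ scales there. Outside this region $Z=1+O(1/A)$. Thus
$$
|q_n(\nu)/q_0(0)-1|\le C/A+C_A\delta,
$$
locally uniformly in $(n,\nu)$. Let $\delta\to0$ and then $A\to\infty$. ∎

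## B The dilogarithm identity

We prove (6.7) for fixed $N$ and non-integer $\Delta$. Put
$$
I_n(a)=\int_a^\infty d\nu\int_{-\infty}^ad\nu'\,K'(\nu-\nu')\,\big[L_n(\nu)L_{n+1}(\nu')+L_{n+1}(\nu)L_n(\nu')\big].
$$
Since $K'$ is odd and $u_n=K*L_n$, we have $I_n'=-L_nu_{n+1}'-L_{n+1}u_n'$.

Write $L_n=L_n(a)+\tilde L_n$, so that $u_n(a)=\frac12L_n(a)+(K*\tilde L_n)(a)$. Expanding $I_n$ gives
$$
I_n=-2u_nu_{n+1}+R_n,
$$
where $R_n$ is bilinear in $\tilde L_n$ and $\tilde L_{n+1}$. Because $|K'|\le\pi K\le\pi e^{-\pi|\nu|}$, it obeys the bound stated after (6.7), with the origin shifted to $a$.

Now consider
$$
J_M=\tfrac12F(\log Y_0)+\sum_{n=1}^M\Big[F(\log Y_n)-\frac{\pi^2}6\Big]+\sum_{n=0}^{M-1}I_n-u_{M+1}^2 .
$$
By (5.1) and $u_{-1}=u_1$, its derivative telescopes:
$$
J_M'=-\tfrac12N\chi'L_0+(L_M-2u_{M+1})\,u_{M+1}'.\tag{B.1}
$$
We use the relation $F(x)+F(-x)=x^2/2+\pi^2/6$ and the algebraic identity
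$$
\tfrac12\sum_{n=1}^M(\mathsf Du_n)^2-2\sum_{n=0}^{M-1}u_nu_{n+1}=u_{M+1}^2-u_1^2+\tfrac12(x_0^2-x_M^2)-\sum_{n=1}^Mx_{n-1}x_n.\tag{B.2}
$$
They bring $J_M$ to the form
$$
J_M=\tfrac12F(\log Y_0)-u_1^2+\tfrac12(x_0^2-x_M^2)-\sum_{n=1}^M\big[F(-\log Y_n)+x_{n-1}x_n\big]+\sum_{n=0}^{M-1}R_n .
$$
By Lemma 4.1, $x_n$ and $u_n'$ are $O(1/r)$, and $1/Y_n=O(r^{-2})$. Therefore $J_M(a)\to\pi^2/12$ as $a\to\infty$, and the integral of the last term in (B.1) is $O(1/M)$. Integrating (B.1) over $(0,\infty)$ and letting $M\to\infty$ gives (6.7).

It remains to evaluate (6.7) for $u_n=\log(n+1)$, $Y_n=n(n+2)$ and $R_n=0$. Let $\mathcal L(x)=\mathrm{Li}_2(x)+\frac12\log x\log(1-x)$ be the Rogers dilogarithm. Then
$$
F(-\log Y_n)=\mathcal L\Big(\frac1{(n+1)^2}\Big)-\tfrac12\,(2u_n-\mathsf Du_n)\,\mathsf Du_n .
$$
By (B.2),
$$
\tfrac12\sum_{n\ge1}(2u_n-\mathsf Du_n)\,\mathsf Du_n=\sum_{n\ge1}x_{n-1}x_n+\tfrac12u_1^2 .
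$$
Since $x_0=u_1$, the right-hand side of (6.7) equals $\pi^2/6+2\sum_{m\ge2}\mathcal L(1/m^2)$. Abel's duplication formula gives $\mathcal L(1/m^2)=2\mathcal L(\frac1m)-2\mathcal L(\frac1{m+1})$. So the sum equals $2\mathcal L(\frac12)=\pi^2/6$, and the total is $\pi^2/2$.
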